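\documentclass[11pt]{amsart}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\CR}{\mathrm{CR}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title{Mirror symmetry and cup product for compactified Prym fibrations}
\author{Claude}
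\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the cup product on a compactified Prym fibration with the Chen--Ruan product on its dual orbifold. For every such fibration with smooth total space, in all degrees, we construct an isomorphism between its relative Chow motive and the orbifold motive of the dual, and we prove that it matches the two products on the associated graded of the perverse filtration. An example shows that the two cohomology rings themselves need not be isomorphic.

This strengthens the main theorem of Larsen \cite{L}, where the two sides are compared by an ungraded linear isomorphism, for good fibrations of degree zero. The proof composes two Fourier transforms and reduces the comparison of products to an identity at a single node.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

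\subsection{Overview}
Let $C$ be a smooth complex projective curve of genus $g\ge2$, with Jacobian $A$, and let $\Gamma:=A[n]$. Hausel and Thaddeus \cite{HT} conjectured that the Hodge numbers of the moduli space of $\mathrm{SL}_n$-Higgs bundles on $C$ are the stringy Hodge numbers of its quotient by $\Gamma$. This was proved in \cite{GWZ}, and again in \cite{MS1} through Ng\^o's theory of endoscopy \cite{N}. It was lifted to absolute motives in \cite{HPL}.

Over the elliptic locus, these moduli spaces are examples of \textit{compactified Prym fibrations} $M\to B$, which can be attached to any family of integral, locally planar covers of $C$. Larsen \cite{L} extended the Fourier theory of Maulik--Shen--Yin \cite{MSY} to this setting, where the dual fibration is the orbifold $M^\vee=[M/\Gamma]$. The main result \cite[Theorem 0.1]{L} concerns fibrations of degree zero which are \textit{good}: they satisfy conditions on smoothness, flatness and supports, and the general curve over each endoscopic locus is nodal. It provides a linear isomorphism $H^*(M)\cong H^*(IM^\vee)$, a motivic lift of the perverse filtration of $M$, and the multiplicativity of this filtration. The isomorphism mixes cohomological degrees, and it is not compared with any product.

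The cohomology of the inertia stack $IM^\vee$ is itself a graded ring $H^*_{\CR}(M^\vee)$, under the product of Chen and Ruan \cite{CR,FG}. So the strongest statement one could hope for is that $H^*(M)$ and $H^*_{\CR}(M^\vee)$ are isomorphic graded rings. We show that this is false, even for good fibrations. We also show that it becomes true for all fibrations, already for relative Chow motives, after passing to the associated graded of the perverse filtration.

\subsection{Main theorem}
Let $B$ be a smooth connected quasiprojective variety of dimension $b$. Let $X\to B$ be a flat projective family of integral, locally planar curves of arithmetic genus $G$, with a finite flat map $\varphi:X\to C\times B$ of degree $n$. Write $J^d$ for the relative compactified Jacobian of degree $d$, and $M^d\subset J^d$ for a fiber of the norm map $J^d\to\Pic^d(C)$. Tensor product is an \'etale $\Gamma$-cover $M^d\times A\to J^d$. Our only assumption is that $M^d$ is smooth. This is equivalent to smoothness of $J^d$, and does not depend on $d$. For arbitrary $d,e\in\BZ$, set
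\[M:=M^d,\qquad M^\vee:=[M^e/\Gamma].\]

We regard points of $A$ as line bundles rigidified at a point $o\in C$. We will see that the fixed locus $(M^e)^\gamma$ has codimension $2d_\gamma$, where the locally constant integer $d_\gamma$ is the age of $\gamma$. The lines $\Hom(F,F\otimes\varphi^*\gamma)$ form a local system $\epsilon_\gamma$ of order dividing $n$ on this locus. Define
\[h_{\CR}(M^\vee):=\bigoplus_{\gamma\in\Gamma}h\big((M^e)^\gamma,\epsilon_\gamma^{d}\big)^\Gamma(-d_\gamma)\]
in the category of relative Chow motives over $B$ \cite{CH}, with complex coefficients. For $d=0$ this is the usual orbifold motive. In general it is twisted by a gerbe, as in \cite{HT}.

To describe its product, let $H$ be generated by $\gamma,\beta\in\Gamma$. The normal bundle of the fixed locus of $H$ is a sum of eigenbundles $N_\chi$, for $\chi\in H^\vee$. Write $\chi(\gamma)=\exp(2\pi i\,a_\chi(\gamma))$ with $0\le a_\chi(\gamma)<1$. The Chen--Ruan product of classes in the sectors $\gamma$ and $\beta$ is \cite{FG,JKK}
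\begin{equation}\label{eq:CR}
x\star y:=\iota_*\big(x|\cdot y|\cdot c_{\mathrm{top}}(\Ob)\big),\qquad \Ob:=\bigoplus_{a_\chi(\gamma)+a_\chi(\beta)>1}N_\chi .
\end{equation}
Here we restrict to the fixed locus of $H$, identify $\epsilon_\gamma\otimes\epsilon_\beta=\epsilon_{\gamma+\beta}$ by composition, and push forward to the fixed locus of $\gamma+\beta$.

\begin{thm}\label{thm:main}
Let $\pi:M\to B$ be any compactified Prym fibration with smooth total space, and let $d,e$ be arbitrary.

(a) There is an isomorphism of relative Chow motives $\psi:h_{\CR}(M^\vee)\to h(M)$. It takes the sector of $\gamma$ to the isotypic component paired with $\gamma$ by the Weil pairing. In particular $H^k_{\CR}(M^\vee)\cong H^k(M)$ as complex mixed Hodge structures, for every $k$.

(b) Both motives have finite filtrations $P_\bullet$ by direct summands, identified by $\psi$, such that $P_k$ realizes the perverse truncation ${}^{\mf p}\tau_{\le k+b}$.

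(c) Both $\star$ and $\cup$ map $P_k\times P_l$ to $P_{k+l}$, and
\[\psi\circ\star-\cup\circ(\psi\times\psi)\quad\text{maps } P_k\times P_l\text{ to }P_{k+l-1}.\]
Thus $\Gr^P\psi$ is an isomorphism of algebras. In particular there is an isomorphism of bigraded rings $\Gr^PH^*_{\CR}(M^\vee)\cong\Gr^PH^*(M)$.
\end{thm}

The associated graded cannot be removed from (c), whatever isomorphism one uses.

\begin{thm}\label{thm:sharp}
For every $C$ and every odd $n\ge7$, there is a good compactified Prym fibration, with $d=e=0$, such that $H^*(M)$ and $H^*_{\CR}(M^\vee)$ are not isomorphic as graded $\BC$-algebras.
\end{thm}

The proof of Theorem \ref{thm:main} also reaches some families with reducible and non-reduced members.

\begin{thm}\label{thm:hitchin}
Let $\mc D$ be a line bundle on $C$ of degree $>2g-2$. Let $M^d$ and $M^e$ be the moduli spaces of stable $\mc D$-twisted $\mathrm{SL}_n$-Higgs bundles with spectral sheaves of degrees $d$ and $e$, and assume that the underlying bundles have degree prime to $n$. Then (a), (b) and (c) hold over the whole Hitchin base.
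\end{thm}

\begin{rmk}
The main point is the comparison of the two products. Multiplicativity of the perverse filtration for the cup product alone has recently been proved for $\mathrm{SL}_n$ Hitchin systems by Wen \cite{W}, and studied for Ng\^o fibrations by Wang--Wang--Yu \cite{WWY}. The closest precedent for Theorems \ref{thm:main}(c) and \ref{thm:sharp} is the work of Bae--Maulik--Shen--Yin \cite{BMSY}. They show that the cohomology ring of a universal fine compactified Jacobian depends on the stability condition, while its perverse associated graded does not.
\end{rmk}

\begin{rmk}
Our method does not cover $\mc D=K_C$ outside the elliptic locus, because the strict inequality of \S\ref{sub:hitchin} fails there. We also do not address whether the associated graded can be removed for Lagrangian fibrations, where multiplicative decompositions are now known in many cases \cite{MSY2}.
\end{rmk}

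\subsection{Approach}
We work with $J^d$ and $J^e$, and remove the factor $A$ at the end. The fixed locus $Y_\gamma\subset J^e$ is itself the compactified Jacobian of a family of partial normalizations. It is therefore the source of two Fourier transforms. The first, $\mf G_\gamma$, goes to $J^d$ and is the analogue of the transform in \cite{L}. The second, $\mf F_\gamma$, is the autoduality of $Y_\gamma$. Arinkin's support argument \cite{A} shows that $\mf G_\gamma\circ\mf F_\gamma^{-1}$ and its inverse have no terms of negative degree, so the term of degree zero is an isomorphism.

As in \cite{MSY,BMSY}, a product is controlled on the associated graded by the top-dimensional cycle of its convolution kernel. We compare these cycles for $\cup$ and $\star$. Both are pulled back from a versal family, where they are determined over nodal curves. This is why no hypothesis on the singularities of the given family is needed. At a node, we use the description of the Poincar\'e sheaf in \cite{FHHO}.

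\subsection{Plan of the paper}
In \S\ref{sec:setup} we describe the Poincar\'e sheaves and the fixed loci. In \S\ref{sec:fourier} we construct the isomorphism and the filtration for compactified Jacobians, and in \S\ref{sec:products} we compare the products. Theorems \ref{thm:main} and \ref{thm:hitchin} are proved in \S\ref{sec:proofs}, and Theorem \ref{thm:sharp} in \S\ref{sec:example}.

\section{Poincar\'e sheaves and fixed loci}\label{sec:setup}
Cohomology, Chow groups and $K$-groups have complex coefficients, and functors are derived unless stated otherwise. We treat disconnected varieties one component at a time.

\subsection{Poincar\'e sheaves}
Let $\mc R\to B$ be the group scheme of degree zero line bundles on the fibers of $X$, trivialized along $\varphi^{-1}(o)$. It is smooth and commutative, with connected fibers. It receives the pullback homomorphism from $A$, and it acts on the stack of rank one torsion-free sheaves. The largest abelian quotient of $\mc R_u$ is the Jacobian of the normalization of $X_u$, whose dimension we denote by $G-\delta(u)$. Since $J^d$ is smooth, every irreducible $T\subset B$ satisfies the Severi inequality \cite[Lemma 4.1]{MS2}
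\begin{equation}\label{eq:severi}
\codim T\ge\delta(T),
\end{equation}
where $\delta(T)$ is the generic value.

The stack of sheaves is a $\Gm$-gerbe over $J^d$. By a sheaf of \textit{weight} $w$ on $J^d$ we mean a sheaf on this gerbe on which $\Gm$ acts with weight $w$. For line bundles $F,x$ on $X_u$ we have the Deligne pairing
\[\langle F,x\rangle=\det R\Gamma(F\otimes x)\otimes\det R\Gamma(F)^{-1}\otimes\det R\Gamma(x)^{-1}\otimes\det R\Gamma(\mc O).\]
If $x=\mc O(\Delta)$ with $\Delta$ in the smooth locus, this is the norm of $F$ along $\Delta$. Pairs of line bundles form an open subset of $J^e\times_BJ^d$ with complement of codimension $\ge2$. Let $\mc P$ be the underived pushforward of $\langle\,,\rangle$ from this subset; it has weights $(d,e)$. Let $\mc P'$ be the pushforward of $\langle\,,\rangle^{-1}$, shifted by $[G]$.

We use the following results of Arinkin \cite{A}. They are \'etale local on $B$, so they hold in all degrees; see \cite[\S4]{MSY}. The sheaf $\mc P$ is maximal Cohen--Macaulay, flat over each factor and compatible with base change. It is given by the formula above when either argument is a line bundle. Evaluation and the Serre trace identify both $\mc P'\circ\mc P$ and $\mc P\circ\mc P'$ with $\mc O_\Delta$, up to a line bundle pulled back from $B$.

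Biadditivity of the Deligne pairing extends by pushforward to isomorphisms
\begin{equation}\label{eq:biadd}
\mc P(F,a\otimes x)\cong\mc P(F,x)\otimes\mc P(F,a),\qquad a\in\mc R,
\end{equation}
and likewise in the first variable. Thus $\mc P(F,-)|_{\mc R}$ is a commutative extension of $\mc R$ by $\Gm$, which acts on the sheaf $\mc P(F,-)$. For $\gamma\in\Gamma$, put $L_\gamma:=\mc P(\varphi^*\gamma,-)=\Nm^*\langle\gamma,-\rangle_C$. These $n$-torsion line bundles on $J^d$ are those attached to the cover $M\times A\to J^d$ by the characters of $\Gamma$. This matching of $\Gamma$ with its characters is the Weil pairing.

\subsection{Relative correspondences}
Let $L$ be a line bundle on $Y$ with $L^n\cong\mc O$. Its flat sections form a local system, and $h(Y,L)$ denotes the corresponding isotypic part of the motive of the $\mu_n$-cover trivializing $L$. An \textit{$L$-sheaf} is a sheaf $E$ with a map $\theta:E\to E\otimes L$ such that $\theta^n=1$. On the cover $\theta$ is an automorphism, and by the class of $E$ we mean its trace $\sum_\zeta\zeta[E_\zeta]$. The Chern character of this class has coefficients in $L$.

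The fibers $(\varphi_*F)_o$ form an $\mc R$-equivariant bundle $W$ of rank $n$ and weight one. As in \cite[\S4]{MSY}, we normalize the Chern character of a sheaf of weight $w$ by the factor $\exp(-w\,c_1(W)/n)$, so that it descends from the gerbe. From now on $\ch$ is this normalized character. Put $W^{[k]}:=([W]/n)^k$ for $k\ge0$, and $W^{[k]}:=([W^\vee]/n)^{-k}$ for $k<0$. This class has rank one and weight $k$.

Let $Z_1,\dots,Z_k$ be smooth and projective over $B$. A class $\mc K$ on $Z_1\times\dots\times Z_k$ with supports in the fiber product defines, through its localized Chern character, a relative correspondence
\[v(\mc K):=\ch(\mc K)\,\td(Z_1)\cdots\td(Z_{k-1})\]
with inputs $Z_1,\dots,Z_{k-1}$ and output $Z_k$, in the sense of \cite[\S2.2]{MSY}. Riemann--Roch gives two rules.

\begin{enumerate}
\item[(V1)] If the support has dimension $\le m$, then so does $v(\mc K)$. Its $m$-dimensional part is the cycle $\cyc(\mc K)$, whose multiplicities are the traces of $\theta$ at the generic points.
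\item[(V2)] If $\mc K_2\otimes\mc K_1$ has weight $w$ along the middle factor, then
\[v(\mc K_2)\circ v(\mc K_1)=v\big(\mathrm{pr}_*(\mc K_2\otimes\mc K_1\otimes W^{[-w]}\otimes U)\big),\]
where $U$ is the class of weight zero with $\ch(U)=\ch(W^{[-w]})^{-1}$.
\end{enumerate}
The class $U$ is a linear combination of $\mc R$-equivariant vector bundles. Indeed, $\ch(W)^n=\ch(W^{\otimes n}\otimes\det W^{-1})$, and similarly for $W^\vee$. Classes of rank zero are nilpotent, so the inverse and the roots of a class of rank one are polynomials in that class.

\subsection{Fixed loci}\label{sub:fixed}
We first place $X$ in a versal family. Embed $X\subset C\times\BP^N\times B$ so that $H^1(X_u,\mc O(1))=0$ for all $u$. Let $B^+$ be the open subset of the Hilbert scheme of $C\times\BP^N$ consisting of integral, locally planar curves which are finite over $C$ and satisfy this vanishing. On such a curve, the image of $T_{\BP^N}$ in the normal bundle has no $H^1$, and it has finite colength because the curve is generically \'etale over $C$. Hence $B^+$ is smooth, and its family $X^+$ is versal at all singular points simultaneously. The compactified Jacobian $J^+$ is then smooth \cite{FGS}. Moreover, in $B^+$ equality in \eqref{eq:severi} forces the general curve over $T$ to be nodal \cite{DH}. Our family is pulled back along a map $B\to B^+$.

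For a subgroup $H\subset\Gamma$ let $Y_H\subset J^e$ be the fixed locus. We abbreviate the subscript $\langle\gamma\rangle$ to $\gamma$.

\begin{prop}\label{prop:fixed}
There is a smooth closed subvariety $B_H\subset B$ and a flat family $X_H\to B_H$ of integral, locally planar partial normalizations $\nu:X_H\to X|_{B_H}$, such that $\nu_*$ identifies the compactified Jacobian of $X_H/B_H$ of degree $e-d_H$ with $Y_H$. Here
\[d_H:=G-p_a(X_H)=\codim B_H,\]
so $Y_H$ has codimension $2d_H$. These objects are transversal pullbacks of the corresponding objects over $B^+$.
\end{prop}

\begin{proof}
Suppose first that $B=B^+$. Let $\hat X\to X$ be the \'etale $H^\vee$-cover defined by the algebra $\bigoplus_{\gamma\in H}\varphi^*\gamma$. If $F$ is fixed by $H$, the isomorphisms $F\cong F\otimes\varphi^*\gamma$ are multiplications by rational sections, so they commute. After rescaling, they make $F$ a module over this algebra. Since $F$ has rank one, it is pushed forward from a component $X'\subset\hat X_u$ which is birational to $X_u$. Conversely, all such pushforwards are fixed.

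These components $X'$ form an open subscheme $\hat B_H$ of the relative Hilbert scheme of $\hat X$. It is proper over $B$. Indeed, over a discrete valuation ring the closure of $X'$ is locally a divisor in a regular threefold, so its special fiber has no embedded points and is again such a component.

Let $f$ be the local equation of a singular point of $X_u$. Above it, $X'$ is the disjoint union of curves $f_\chi=0$, one on each sheet of $\hat X$, where $f=\prod f_\chi$ and the $f_\chi$ are pairwise coprime. Deforming $X'$ along with $X_u$ amounts to deforming these factorizations, up to units. The $f_\chi$ can be deformed freely, so versality shows that $\hat B_H$ is smooth. The map $(\dot f_\chi)\mapsto\sum\dot f_\chi\,f/f_\chi$ from $\bigoplus\mc O/(f_\chi)$ to $\mc O/(f)$ is injective. Its image contains the Jacobian ideal and has colength $\sum_{\{\chi,\chi'\}}(f_\chi\cdot f_{\chi'})$, which is the local drop in arithmetic genus. By versality, $\hat B_H\to B$ is therefore an immersion of codimension $d_H$.

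The group $H^\vee$ permutes the components of $\hat X_u$ simply transitively. So $B_H:=\hat B_H/H^\vee$ is a closed subvariety of $B$, and the universal $X'$ descends to a family $X_H$. Its compactified Jacobian is reduced \cite{AIK}, and $\nu_*$ is a proper bijection from it to the smooth variety $Y_H$. Hence $\nu_*$ is an isomorphism.

In general, $J^e=J^+\times_{B^+}B$ is smooth of the expected dimension, so $TJ^+\oplus TB\to TB^+$ is onto. At a fixed point it remains onto after taking $H$-invariants. Thus $Y_H^+\to B^+$, and with it $B_H^+$, is transversal to $B\to B^+$, and everything pulls back.
\end{proof}

In particular $\epsilon_\gamma$ is pulled back from $B_\gamma$, with fiber $H^0(X_{\gamma,u},\nu^*\varphi^*\gamma)$. We write $\mc P_\gamma$ and $\mc P'_\gamma$ for the Poincar\'e kernels of the family $X_\gamma$, on $Y_\gamma\times_BY_\gamma$. The shift in $\mc P'_\gamma$ is $[G-d_\gamma]$.

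\subsection{Nodal curves}\label{sub:nodal}
Suppose $B=B^+$, and let $u\in B_H$ be a point with $X_u$ nodal. Replace $B$ by a small \'etale neighborhood of $u$; line bundles from the base may then be ignored. Choose a section through the smooth locus, away from $\varphi^{-1}(o)$. Use it to identify all $J^d$ with $J:=J^0$ and to normalize the universal sheaf $x$.

Each node $s$ persists over a smooth principal divisor $B_s\subset B$, and these divisors are transversal. Let $X_s$ be the normalization of $X|_{B_s}$ at $s$, and let $p=p_s$ and $q=q_s$ be the two branches. The divisor $J|_{B_s}$ has normal crossings along the locus $\iota:Y_s\hookrightarrow J$ of sheaves pushed forward from $X_s$. Its normalization $j_s:E_s\to J$ is the presentation scheme \cite{AK}. This is the $\BP^1$-bundle of pairs $(x',\ell)$, with $x'$ a sheaf on $X_s$ and $\ell\subset x'_p\oplus x'_q$ a line, and $j_s(x',\ell)$ is the preimage of $\ell$ in the pushforward of $x'$. The sections
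\[0_s:=\{\ell=x'_p\},\qquad\infty_s:=\{\ell=x'_q\}\]
map isomorphically to $Y_s$. Their normal bundles are $w_s^{-1}$ and $w_s$ respectively, where $w_s:=x_p\otimes x_q^{-1}$ and we view points of $Y_s$ as sheaves on $X_s$. Locally, $J$ is the product of these structures over the nodes.

For $z\in\mu_n$, let $t_{s,z}$ be the $n$-torsion line bundle on $X$ which equals $j_s(\mc O,\langle(1,z)\rangle)$ over $u$. It acts on $E_s$ by $\mathrm{diag}(1,z)$, hence on $w_s$ by $z^{-1}$. The bundle $L_{s,z}:=\mc P(t_{s,z},-)$ has a flat trivialization $\tau_z$ on $E_s$, which we choose multiplicatively in $z$. It satisfies
\begin{equation}\label{eq:monodromy}
\tau_z|_{\infty_s}=z\cdot\tau_z|_{0_s}\quad\text{on }Y_s.
\end{equation}
To see this, restrict to the Abel curve $y\mapsto\mf m_y^\vee$. There $L_{s,z}$ is $t_{s,z}$ itself, and the curve tends to $\infty_s$ as $y\to p$ and to $0_s$ as $y\to q$.

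For $\gamma\in H$ we have $\varphi^*\gamma\cong\bigotimes_st_{s,z_s(\gamma)}$, for characters $z_s$ of $H$. Exchanging $p$ and $q$ inverts $z_s$. The curve $X_\gamma$ separates the nodes with $z_s(\gamma)\ne1$, and $Y_\gamma$ is the intersection of the corresponding $Y_s$. Its normal bundle is $N=\bigoplus(w_s\oplus w_s^{-1})$, with characters $z_s^{-1}$ and $z_s$.

Since $\delta\ge d_H$ on $B_H^+$, the general curve over each of its components is nodal. So, for any $B$, the age of $\gamma$ is $d_\gamma$, and $\det(1-\gamma|N)=\prod|1-z_s(\gamma)|^2$ is positive. Define
\begin{equation}\label{eq:const}
c_\gamma:=(-i)^{d_\gamma}\det(1-\gamma|N)^{1/2}=\prod_{z_s(\gamma)\ne1}\big(-i\,|1-z_s(\gamma)|\big).
\end{equation}

\section{Fourier transforms}\label{sec:fourier}
In this section we compare the motives
\[\mf h_\gamma:=h(Y_\gamma,\epsilon_\gamma^d)(-d_\gamma),\qquad\mf k_\gamma:=h(J^d,L_\gamma).\]
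Formula \eqref{eq:CR} defines a product $\star$ on $\bigoplus\mf h_\gamma$, and $\bigoplus\mf k_\gamma=h(M\times A)$ carries the cup product.

Let each of $Z_1,\dots,Z_k$ be a component of some $Y_\gamma$, or a compactified Jacobian of $X$. Write $\dim Z_i=b+G-2d_i$ and $S:=Z_1\times_B\dots\times_BZ_k$. A cycle on $S$ has \textit{degree} $r$ if its dimension is $b+G-\sum d_i-r$. Degrees add under composition. Morphisms between the motives above have degree zero, and so do the two products.

\subsection{The Arinkin support inequality}
The following is the argument of \cite[\S7]{A}, as used in \cite[\S3]{MSY} and \cite[\S4.1]{L}, in the generality that we need.

\begin{defn}
Let $Y$ be proper over $B$, with an action of $\mc R$. A coherent sheaf $\mc E$ on $S\times_BY$, of weight zero along $Y$, is \textit{admissible} if the following hold.
\begin{enumerate}
\item The action on $Y$ lifts to an action on $\mc E$ of a commutative extension of $\mc R\times_BS$ by $\Gm$, with $\Gm$ acting by scalar multiplication.
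\item For $s\in S_u$, let $\eta(s)\in\Pic(\mc R_u)$ be the class of the extension. Translating the last coordinate of $s$ by $a\in\mc R_u$ multiplies $\eta(s)$ by $\mc P(a,-)^{\pm1}$.
\end{enumerate}
In (1) we also allow, in place of $\mc R$, a smooth commutative group scheme with connected fibers and a fiberwise isogeny to $\mc R$.
\end{defn}

Consider a tensor product of $\mc R$-equivariant sheaves and Poincar\'e kernels, where each kernel has one argument in $Y$, and the other is a coordinate of $S$ or a fixed line bundle. If the total weight along $Y$ is zero and the last coordinate occurs exactly once, then its cohomology sheaves are admissible. This follows from \eqref{eq:biadd}, since Tor sheaves commute with pullback along the two flat maps $\mc R\times_BY\to Y$.

\begin{lem}\label{lem:support}
Let $\mc E$ be admissible. Then $\mathrm{pr}_{S*}\mc E$ is supported on $S_\eta:=\{s:\eta(s)\text{ is trivial}\}$, and every irreducible subvariety $T\subset S_\eta$ satisfies
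\[\dim T\le b+(k-1)G-\textstyle\sum d_i .\]
Hence $v(\mathrm{pr}_{S*}\mc E)$ has degree $\ge(2-k)G$. If equality holds for $T$, then its image in $B$ gives equality in \eqref{eq:severi}, and its general point consists of line bundles on the respective curves.
\end{lem}

\begin{proof}
The fiber of $R^i\mathrm{pr}_{S*}\mc E$ at $s$ is a finite-dimensional representation of the extension. If it is nonzero, it contains an eigenvector, whose character splits the extension. This proves the first claim.

The bundle $\mc P(a,-)$ on $\mc R_u$ is pulled back from the Jacobian of the normalization, where it corresponds to the image of $a$ under the principal polarization. The acting group maps onto this Jacobian with affine kernel. That kernel has countably many characters, so pullback on $\Pic^0$ has countable kernel. For fixed $s$, the set of $a$ with $a\cdot s\in S_\eta$ thus lies in countably many subvarieties of $\mc R_u$ of codimension $G-\delta(u)$.

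Let $V\subset S_u$ be closed and invariant. Pulling $T\cap V$ back along the smooth action map $\mc R_u\times V\to V$, we obtain
\[\dim(T\cap V)\le\dim V-G+\delta(u).\]
Apply this to $V=S_u$, of dimension $kG-\sum d_i$, and to the complement of the locus of line bundles, which has smaller dimension \cite{AIK}. The remaining claims follow from \eqref{eq:severi} and (V1).
\end{proof}

\subsection{The isomorphism}
On $Y_\gamma$ we have $F\otimes\epsilon_\gamma\cong F\otimes\varphi^*\gamma$. By \eqref{eq:biadd}, this makes the restriction of $\mc P$ to $Y_\gamma\times J^d$ an $(\epsilon_\gamma^{-d}\boxtimes L_\gamma)$-sheaf. We give $\mc P'$ the dual structure. Let $\lambda_\gamma$ be the trace of $\gamma$ on $\sum(-1)^i\wedge^iN^\vee$, where $N$ is the normal bundle of $Y_\gamma$. It has nonzero rank $\det(1-\gamma|N)$, so its inverse is a combination of $\mc R$-equivariant bundles. Define correspondences of mixed degree
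\begin{align*}
\mf F_\gamma&:=v(\mc P_\gamma),&\mf G_\gamma&:=c_\gamma^{-1}\,v(\mc P|_{Y_\gamma\times J^d}),\\
\mf F'_\gamma&:=v(\mc P'_\gamma),&\mf G'_\gamma&:=c_\gamma\ch(\lambda_\gamma)^{-1}\,v(\mc P'|_{J^d\times Y_\gamma}).
\end{align*}
Here $\mf F_\gamma$ and $\mf F'_\gamma$ act on $\mf h_\gamma$, while $\mf G_\gamma$ goes from $\mf h_\gamma$ to $\mf k_\gamma$ and $\mf G'_\gamma$ goes back.

\begin{prop}\label{prop:iso}
(i) The compositions $\mf F'_\gamma\mf F_\gamma$, $\mf F_\gamma\mf F'_\gamma$, $\mf G'_\gamma\mf G_\gamma$ and $\mf G_\gamma\mf G'_\gamma$ equal the identity up to terms of positive degree. In particular $\mf F_\gamma$ and $\mf G_\gamma$ are invertible.

(ii) The correspondence $\Psi_\gamma:=\mf G_\gamma\circ\mf F_\gamma^{-1}$ and its inverse have degree $\ge0$. Its part of degree zero is an isomorphism $\psi_\gamma:\mf h_\gamma\to\mf k_\gamma$.
\end{prop}

\begin{proof}
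(i) For $\mf F_\gamma$ this is Arinkin's theorem for $X_\gamma$. For $\mf G_\gamma$, note that the identifications of $\mc P'\circ\mc P$ and $\mc P\circ\mc P'$ with the diagonal commute with the action of $\gamma$, since evaluation and trace do.

Composing the two restricted kernels along $J^d$ gives the restriction of $\mc P'\circ\mc P$ to $Y_\gamma\times Y_\gamma$. The trace of $\gamma$ on the restriction of $\mc O_\Delta$ is $\Delta_*\lambda_\gamma$, by the excess intersection formula. This proves the claim for $\mf G'_\gamma\mf G_\gamma$.

For the other order, recall the Lefschetz formula \cite{T}: the trace of $\gamma$ on a proper pushforward along $J^e$ is the pushforward along $Y_\gamma$ of the trace on the restriction, divided by $\lambda_\gamma$. The kernel $\mc P\otimes\mc P'$ has weight zero along $J^e$, and it is $\gamma$-equivariant once we pass to the covers of the outer factors trivializing $L_\gamma$. The formula gives $\mf G_\gamma\mf G'_\gamma=v(\mc P\circ\mc P')$, as required.

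Correspondences of positive degree are nilpotent, so invertibility follows. Each inverse differs from the primed correspondence by a factor $1+(\text{positive degree})$, which may be placed on either side.

(ii) By (V2) and Lemma \ref{lem:support}, with $k=2$ and $Y=Y_\gamma$, both $\mf G_\gamma\mf F'_\gamma$ and $\mf F_\gamma\mf G'_\gamma$ have degree $\ge0$. So do $\Psi_\gamma$ and $\Psi_\gamma^{-1}$, and their parts of degree zero are therefore inverse to each other.
\end{proof}

\subsection{Projectors and homological realization}
Here we follow \cite[\S\S2.5, 3.5]{MSY}. Fix $\gamma$, and let $\mf F_i$ and $\mf F_i^{-1}$ be the parts of degree $i-G$ of $\mf F_\gamma$ and $\mf F_\gamma^{-1}$. Put
\[\mf p_k:=\sum_{i\le k}\mf F_i\circ\mf F^{-1}_{2G-i}.\]

\begin{prop}\label{prop:filtration}
The $\mf p_k$ are projectors. Their images $P_k\mf h_\gamma$ form a finite increasing filtration, which realizes ${}^{\mf p}\tau_{\le k+b}$. Moreover
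\begin{equation}\label{eq:degrees}
\deg\big((1-\mf p_k)\circ\mf F_\gamma\big)\ge k+1-G,\qquad\deg\big(\mf F_\gamma^{-1}\circ\mf p_k\big)\ge G-k.
\end{equation}
\end{prop}

\begin{proof}
The $m$-th Adams operation on $K$-theory with supports multiplies $\ch_j$ by $m^j$, and it sends $[\mc P_\gamma]$ to a combination of direct summands of $\mc P_\gamma^{\otimes m}$, cut out by the symmetric group \cite[\S3.5]{MSY}. The correspondence of this class is $\sum_jm^j\mf F_j$, up to an invertible class on the source. By Lemma \ref{lem:support}, the composition $\mf F_\gamma^{-1}\circ\sum_jm^j\mf F_j$ has degree $\ge0$. As this holds for all $m\ge1$, we obtain
\[\mf F_i^{-1}\circ\mf F_j=0\quad\text{for }i+j<2G.\]
Together with $\sum_i\mf F_i\circ\mf F^{-1}_{2G-i}=1$, this gives \eqref{eq:degrees}, and it gives $(1-\mf p_l)\circ\mf p_k=0$ for $l\ge k$. So the $\mf p_k$ are projectors with nested images.

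Since $Y_\gamma$ is the smooth compactified Jacobian of a family of integral, locally planar curves, every simple summand of the realization of $\mf h_\gamma$ is supported on a whole component of $B_\gamma$ \cite{N,MY}. The perverse degrees of the image and kernel of $\mf p_k$ can thus be read off where $X_\gamma$ is smooth. On such a fiber $\mf F_\gamma$ is the classical Fourier transform, and $\mf p_k$ projects onto $\bigoplus_{j\le k-d_\gamma}H^j$. After the Tate twist, $H^j$ lies in perverse degree $j+(b-d_\gamma)+2d_\gamma$. This proves the claim on realizations.
\end{proof}

We set $P_k\mf k_\gamma:=\psi_\gamma(P_k\mf h_\gamma)$. This also realizes ${}^{\mf p}\tau_{\le k+b}$, because $\psi_\gamma$ is an isomorphism over $B$.

\begin{lem}\label{lem:formal}
Let $\mf n$ be a correspondence among the motives $\mf h_\gamma$ with $r\in\{1,2\}$ inputs. Suppose that $\mf n':=\mf F^{-1}\circ\mf n\circ\mf F^{\times r}$ has degree $\ge s-(r-1)G$. Then the part of $\mf n$ of degree zero maps $P_{k_1}\times\dots\times P_{k_r}$ to $P_k$, where $k=\sum k_i-s$.
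\end{lem}

\begin{proof}
We have
\[(1-\mf p_k)\circ\mf n\circ\textstyle\prod\mf p_{k_i}=\big((1-\mf p_k)\mf F\big)\circ\mf n'\circ\prod\big(\mf F^{-1}\mf p_{k_i}\big).\]
By \eqref{eq:degrees}, its degree is at least $(k+1-G)+s-(r-1)G+\sum(G-k_i)=1$. So its part of degree zero vanishes.
\end{proof}

\section{Comparison of the products}\label{sec:products}
The goal of this section is the Jacobian form of Theorem \ref{thm:main}(c). Fix $\gamma,\beta\in\Gamma$, and put $\alpha:=\gamma+\beta$ and $H:=\langle\gamma,\beta\rangle$.

\begin{thm}\label{thm:jac}
The products $\star$ and $\psi_\alpha^{-1}\circ\cup\circ(\psi_\gamma\times\psi_\beta)$ map $P_k\mf h_\gamma\times P_l\mf h_\beta$ to $P_{k+l}\mf h_\alpha$, and their difference maps it to $P_{k+l-1}\mf h_\alpha$.
\end{thm}

\subsection{The convolution kernels}
We need to twist the obstruction class by a line bundle. In the notation of the proof of Proposition \ref{prop:fixed}, the intersection of $X'$ with a nontrivial $H^\vee$-translate is cut out locally on $X'$ by one of the $f_\chi$. These intersections descend to relative Cartier divisors $\Theta_\chi\subset X_H$, for $1\ne\chi\in H^\vee$. We index them so that, on a nodal curve, $\Theta_\chi$ consists of the $p_s$ with $z_s=\chi$ and the $q_s$ with $z_s=\chi^{-1}$. Let $\Theta$ be the sum of those $\Theta_\chi$ for which
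\[a_\chi(\gamma)>0,\qquad a_\chi(\beta)>0,\qquad a_\chi(\gamma)+a_\chi(\beta)\le1.\]
Let $\Lambda$ be the line bundle on $Y_H$ given by pairing with $\mc O(\Theta)$ on $X_H$. Counting on a nodal curve shows that its weight is $\deg\Theta=d_\gamma+d_\beta-d_\alpha$.

Define two classes with supports in $Y_\gamma\times_BY_\beta\times_BY_\alpha$:
\begin{align*}
\mc K_\cup&:=\mathrm{pr}_*\big(\mc P|_{Y_\gamma}\otimes\mc P|_{Y_\beta}\otimes\mc P'|_{Y_\alpha}\otimes W^{[-e]}\big),\\
\mc K_\star&:=\mathrm{pr}_*\big(\mc P_\gamma\otimes\mc P_\beta\otimes\mc P'_\alpha\otimes\lambda_{-1}(\Ob^\vee)\otimes\Lambda\otimes W^{[-e]}\big).
\end{align*}
The first pushforward is along $J^d$ and the second along $Y_H$. In both cases the total weight along that factor is zero. By Lemma \ref{lem:support}, both supports have dimension at most $b+2G-d_\gamma-d_\beta-d_\alpha$. We take cycles in this dimension.

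\begin{prop}\label{prop:cycles}
We have $\cyc(\mc K_\cup)=(-1)^{d_\alpha}c_\gamma c_\beta c_\alpha\cdot\cyc(\mc K_\star)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:jac}, given Proposition \ref{prop:cycles}]
Let $\mf m_\cup$ be the cup product followed by multiplication by $\ch(W^{[-e]})$. Let $O$ be the class of weight zero on $Y_H$ having the same Chern character as $\lambda_{-1}(\Ob^\vee)\otimes\Lambda\otimes W^{[-e]}$. Let $\mf m_\star$ be the correspondence obtained by applying $v$ to the diagonal pushforward of $O$ to $Y_\gamma\times Y_\beta\times Y_\alpha$. Both have degree $\ge0$, and their parts of degree zero are $\cup$ and $\star$. By Riemann--Roch,
\begin{align*}
\mf G'_\alpha\circ\mf m_\cup\circ(\mf G_\gamma\times\mf G_\beta)&=\frac{c_\alpha}{c_\gamma c_\beta}\ch(\lambda_\alpha)^{-1}v(\mc K_\cup),\\
\mf F'_\alpha\circ\mf m_\star\circ(\mf F_\gamma\times\mf F_\beta)&=v(\mc K_\star).
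\end{align*}
These have degree $\ge-G$. The rank of $\lambda_\alpha$ is $(-1)^{d_\alpha}c_\alpha^2$, so by Proposition \ref{prop:cycles} their parts of degree $-G$ agree. This remains true with $\mf G_\alpha^{-1}$ and $\mf F_\alpha^{-1}$ in place of $\mf G'_\alpha$ and $\mf F'_\alpha$. Now apply Lemma \ref{lem:formal} with $s=0$ to $\mf m_\star$ and to $\Psi_\alpha^{-1}\circ\mf m_\cup\circ(\Psi_\gamma\times\Psi_\beta)$, and with $s=1$ to their difference.
\end{proof}

\subsection{An identity at one node}
We return to the setting of \S\ref{sub:nodal}, fix a node $s$, and drop it from most of the notation. For $z\ne1$, let $Q_s(z)$ be the $L_{s,z}$-sheaf $j_*\mc O(-\infty)$, with $\theta=\tau_z$. On $Y_s$ we trivialize $L_{s,z}$ by $\tau_z|_0$.

\begin{lem}\label{lem:node}
The following identities of classes hold, and they come from exact sequences of $\mc R$-equivariant sheaves:
\[Q_s(z)\cdot Q_s(z')=-(1-z)(1-z')\,\iota_*w^{-1},\qquad\iota^*Q_s(z)=(1-z)(1-w^{-1}).\]
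\end{lem}

\begin{proof}
Put $V:=\mc O(-\infty)$, so that $V|_0=\mc O$ and $V|_\infty=w^{-1}$. Since $B_s$ is principal, the conormal bundle of the immersion $j$ is $\mc O(0+\infty)$. We compute $j^*Q_s(z')$ along the three components of $E\times_JE$. The diagonal contributes
\[[V]-[V(0+\infty)]=-0_*w^{-1}-\infty_*1.\]
The other two components contribute $V|_\infty$ placed on $0$, and $V|_0$ placed on $\infty$. By \eqref{eq:monodromy}, $\theta$ acts on these by $z'$ and $z'^{-1}$ relative to $\tau_{z'}$. Thus
\[j^*Q_s(z')=(z'-1)\,0_*w^{-1}+(z'^{-1}-1)\,\infty_*1.\]
Multiply by $V$ and push forward. By \eqref{eq:monodromy} the second term acquires the factor $zz'$, and we get
\[\big((z'-1)+zz'(z'^{-1}-1)\big)\,\iota_*w^{-1}=-(1-z)(1-z')\,\iota_*w^{-1}.\]

Along $Y_s$, the branches of $J|_{B_s}$ through $0$ and $\infty$ have conormal bundles $w^{-1}$ and $w$. Hence $\iota^*Q_s(z)=(1-w^{-1})+z\,w^{-1}(1-w)$, which is the second identity.
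\end{proof}

\subsection{Proof of Proposition \ref{prop:cycles}}\leavevmode

\textbf{Step 1: reduction to nodal curves.}
By Proposition \ref{prop:fixed} and flatness of the Poincar\'e sheaves, $\mc K_\cup$ and $\mc K_\star$ are the pullbacks, as classes with supports, of the corresponding classes over $B^+$. Localized Chern characters commute with refined Gysin pullback, so their cycles are pulled back too. We may therefore assume $B=B^+$. By Lemma \ref{lem:support}, the general point of each component of either cycle lies over a nodal curve and consists of line bundles. So we may work in the setting of \S\ref{sub:nodal}, over the open sets of line bundles in $Y_\gamma$, $Y_\beta$ and $Y_\alpha$.

Put $(\gamma_1,\gamma_2,\gamma_3):=(\gamma,\beta,-\alpha)$, and let $I_j$ be the set of nodes with $z_s(\gamma_j)\ne1$. A node with $z_s\ne1$ belongs to two or three of these sets. If it belongs to all three, we name its branches so that $\sum_ja_{z_s}(\gamma_j)=1$ rather than $2$. As $H$ acts on $w_s$ by $z_s^{-1}$, we then have
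\begin{equation}\label{eq:ob}
\Ob=\bigoplus_{s\in I_1\cap I_2\cap I_3}w_s .
\end{equation}

\textbf{Step 2: reduction to classes on $J$.}
Let $\mc A:=\Pic^0(X/B)\subset J$. For an $\mc R$-equivariant sheaf $E$ on $J$, the pushforward of $\mc P\otimes W^{[-e]}\otimes E$ to $\mc A$ has support of dimension $\le b$, by Lemma \ref{lem:support} with $k=1$. Its $b$-dimensional cycle $Z(E)$ is additive in exact sequences of such sheaves. If $E$ has an automorphism of finite order, we take traces as usual. Consider the sections
\[F_1:=\nu_*\mc O\Big(-\sum_{I_1}p_s\Big),\quad F_2:=\nu_*\mc O\Big(-\sum_{I_2}p_s\Big),\quad F_3:=\nu_*\mc O\Big(-\sum_{I_3}q_s\Big)\]
of the three fixed loci. The maps $\mc A|_{B_{\gamma_j}}\to Y_{\gamma_j}$, $a\mapsto a\otimes F_j$, are smooth and surject onto the line bundles. Pull back the kernels along these maps, and push forward to $\mc A\times_B\mc A\times_B\mc A$. This operation is injective on cycles. Let $m(a_1,a_2,a_3):=a_1a_2a_3^{-1}$. By \eqref{eq:biadd}, the two cycles become
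\[(-1)^G\,m^*Z(Q_1Q_2Q_3)\quad\text{and}\quad(-1)^{G-d_\alpha}\,m^*Z(\iota_{H*}Q).\]
Here $\iota_H$ is the inclusion of $Y_H$, and
\begin{gather*}
Q_1:=\mc P(F_1,-),\qquad Q_2:=\mc P(F_2,-),\qquad Q_3:=\mc P(F_3^\vee,-),\\
Q:=\lambda_{-1}(\Ob^\vee)\otimes\Lambda\otimes\bigotimes_{I_1}x_{p_s}^{-1}\otimes\bigotimes_{I_2}x_{p_s}^{-1}\otimes\bigotimes_{I_3}x_{q_s}.
\end{gather*}
For the second cycle we used that $\mc P_{\gamma_j}(\nu^*a,x)$ and $\mc P(a,\nu_*x)$ differ by a line bundle on $\mc A|_{B_{\gamma_j}}$, which does not affect multiplicities. Since $c_{-\alpha}=c_\alpha$, it remains to prove, using equivariant exact sequences, that
\begin{equation}\label{eq:goal}
Q_1Q_2Q_3=c_{\gamma_1}c_{\gamma_2}c_{\gamma_3}\cdot\iota_{H*}Q .
\end{equation}

\textbf{Step 3: the right side.}
The factors of $Q$ at a node are as follows.
\[
\begin{array}{c|c|c}
\text{sets containing }s&\text{factor of }\Lambda&\text{factor from the }F_j\\\hline
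I_1,I_2&x_p\,x_q&x_p^{-2}\\
I_1,I_3\ \text{ or }\ I_2,I_3&1&x_p^{-1}x_q\\
I_1,I_2,I_3&x_p&x_p^{-2}x_q
\end{array}
\]
In each row the product is $w_s^{-1}$. By \eqref{eq:ob},
\begin{equation}\label{eq:Q}
Q=\prod_{z_s\ne1}w_s^{-1}\prod_{s\in I_1\cap I_2\cap I_3}(1-w_s^{-1}).
\end{equation}

\textbf{Step 4: the left side.}
Let $\nu$ normalize a set $I$ of nodes of a nodal curve, and let $F'$ be a line bundle on the partial normalization. By \cite[Theorem A]{FHHO}, the sheaf $\mc P(\nu_*F',-)$ is the pushforward of $\langle F',x'\rangle\otimes\bigotimes_{s\in I}\ell_s$ from the presentation scheme, which is the fiber product of the $E_s$ over $J$. This fiberwise statement holds locally in our families. Indeed, both sides are flat families of simple sheaves over a reduced base, so the seesaw principle applies; compare \cite[\S3.2.2]{L}.

Now $\ell_s\otimes(x'_{p_s})^{-1}=\mc O(-\infty_s)$ and $F_3^\vee=\nu_*\mc O(-\sum_{I_3}p_s)$. Hence, as sheaves,
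\[Q_j\cong\bigotimes_{s\in I_j}Q_s\big(z_s(\gamma_j)\big),\qquad j=1,2,3.\]
On both sides, $\theta$ is given by a flat trivialization of $L_{\gamma_j}$ on the presentation scheme, so the two structures differ by a constant. These three constants have product one. To see this, trivialize $\epsilon_\gamma$ and $\epsilon_\beta$, and use the product for $\epsilon_\alpha$. At a point $x=\mc O(\Delta)$ with $\Delta$ in the smooth locus, $\theta$ is the norm along $\Delta$ of the chosen trivialization of $\nu^*\varphi^*\gamma_j$. This is multiplicative in $\gamma_j$, and so are the $\tau_z$.

We can therefore compute $Q_1Q_2Q_3$ one node at a time, using Lemma \ref{lem:node}. A node in two of the sets has values $z$ and $z^{-1}$, and it contributes
\[-(1-z)(1-z^{-1})\,\iota_*w_s^{-1}=\big(-i\,|1-z|\big)^2\,\iota_*w_s^{-1}.\]
A node in all three has values $z_j=e^{2\pi ia_j}$ with $\sum a_j=1$. Since $1-z_j=-i\,|1-z_j|\,e^{\pi ia_j}$, it contributes
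\[-\prod_j(1-z_j)\cdot\iota_*\big(w_s^{-1}(1-w_s^{-1})\big)=\prod_j\big(-i\,|1-z_j|\big)\cdot\iota_*\big(w_s^{-1}(1-w_s^{-1})\big).\]
The $Y_s$ with $z_s\ne1$ meet transversally in $Y_H$. Multiplying over these nodes and comparing with \eqref{eq:const} and \eqref{eq:Q}, we obtain \eqref{eq:goal}. \qed

\section{From Jacobians to Pryms}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
Write $M_\gamma:=(M^e)^\gamma$. The map $M_\gamma\times A\to Y_\gamma$ is a $\Gamma$-cover, and torsion translations act trivially on $h(A)$. Hence
\[\mf h_\gamma=h(M_\gamma,\epsilon_\gamma^d)^\Gamma(-d_\gamma)\otimes h(A),\qquad\mf k_\gamma=h(M)_\kappa\otimes h(A),\]
where $\kappa$ is the character paired with $\gamma$. The unit of $h(A)$ embeds $h_{\CR}(M^\vee)$ in $\bigoplus\mf h_\gamma$ and $h(M)$ in $\bigoplus\mf k_\gamma$, as direct summands. These embeddings respect the products, since the fixed loci and their normal bundles in $M^e\times A$ are pulled back from both $M^e$ and $J^e$.

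We claim that $\psi_\gamma$ identifies these summands. It is the part of degree zero of $\mf G_\gamma\mf F'_\gamma$, so it is a combination of subvarieties $T\subset S_\eta$ of the maximal dimension in Lemma \ref{lem:support}. Here $\eta(F,x)=\mc P_\gamma(F,-)^{-1}\otimes\mc P(-,x)$ is unchanged by the diagonal action of $A$. So $A\cdot T\subset S_\eta$, and therefore $A\cdot T=T$. Pull $T$ back to $(M_\gamma\times A)\times_B(M\times A)$. Composing with the unit means pushing forward along the first copy of $A$. The result is invariant under the second copy, so it is pulled back from $M_\gamma\times_BM$. Thus $\psi_\gamma$ maps the first summand into the second. The same argument applies to $\psi_\gamma^{-1}$, which proves (a).

Let $\Pi$ be the projector of $\mf h_\gamma$ onto its summand given by restriction to $0\in A$. It is $|\Gamma|^{-1}$ times the cycle of
\[M_\gamma\times A\to Y_\gamma\times_BY_\gamma,\qquad(y,a)\mapsto(y,a\otimes y).\]
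Let $\mf n$ be obtained by applying $v$ to the pushforward of $\mc O$ along this map. Its part of degree zero is $|\Gamma|\,\Pi$. The kernel of $\mf F'_\gamma\circ\mf n\circ\mf F_\gamma$ is the pushforward along $M_\gamma\times A$ of
\[\mc P_\gamma(F_1,y)\otimes\mc P'_\gamma(a\otimes y,F_2).\]
Let $\mc R_0$ be the identity component of the kernel of $\Nm:\mc R\to A$. The group $\mc R_0\times A$ acts on $M_\gamma\times A$ and maps to $\mc R$ by a fiberwise isogeny. By \eqref{eq:biadd}, the cohomology sheaves of the product above are admissible for this group. Lemmas \ref{lem:support} and \ref{lem:formal} show that $\Pi$ preserves each $P_k\mf h_\gamma$.

Define $P_kh_{\CR}(M^\vee):=\bigoplus_\gamma\Pi(P_k\mf h_\gamma)$, and let $P_kh(M)$ be its image under $\psi$. These are direct summands, and (b) follows from Proposition \ref{prop:filtration}. A correspondence which lands both in the image of $\Pi$ and in $P_k\mf h_\gamma$ lands in $\Pi(P_k\mf h_\gamma)$. So (c) follows from Theorem \ref{thm:jac}. \qed

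\subsection{Proof of Theorem \ref{thm:hitchin}}\label{sub:hitchin}
Now $B$ is the Hitchin base, $X$ is the spectral curve, and $J^d$ is the moduli space of stable trace-free Higgs bundles. It is smooth, and flat and projective over $B$. We take for $\mc R$ the identity component of the group defined before; it preserves stability. Let $B^\circ$ be the locus of integral curves, whose complement has codimension $\ge2$.

We used Arinkin's equivalence only to compute the leading terms in Proposition \ref{prop:iso}(i). It is therefore enough to extend the kernels equivariantly and to show that all leading terms are determined over $B^\circ$. We check the inputs in turn.

\textit{A strict inequality.} Write $X_u=\sum m_iX_i$, with $X_i$ distinct integral curves of degree $n_i$ over $C$. Then $G-\delta(u)$ is the sum of their geometric genera. Put $l:=\deg\mc D-2g+2>0$. In rank $r$, the dimension of the $\mathrm{GL}_r$ Hitchin base exceeds the arithmetic genus of the spectral curves by $rl-1$. Apply \eqref{eq:severi} to each $X_i$. In the $\mathrm{GL}_n$ base, the curves with given $(m_i,n_i)$ and $\delta$ then form a set of dimension at most $G-\delta+\sum(n_il-1)$. Unless $X_u$ is integral, this is less than $G-\delta+nl-1$. Fixing the trace does not change codimensions. So \eqref{eq:severi} holds, and it is strict when $T\cap B^\circ=\emptyset$.

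\textit{Fixed loci.} Let $\gamma$ have order $m$. Then $Y_\gamma$ is the quotient, by a free action of $\BZ/m$, of a Hitchin system of rank $n/m$ on the cyclic cover of $C$ defined by $\gamma$, and the base of that system is finite over $B$ \cite[\S1]{MS1}. So $Y_\gamma$ has codimension $2d_\gamma$, and its fibers over $B$ have dimension $G-d_\gamma$. As $\delta\ge d_\gamma$ on its image, the strict inequality shows that $Y_\gamma|_{B^\circ}$ is dense. The full support statement used in Proposition \ref{prop:filtration} is the theorem of Chaudouard--Laumon \cite{CL} for this Hitchin system.

\textit{Kernels.} Define $\mc P$ and $\mc P'$ by pushing forward from the pairs of line bundles on integral spectral curves. The complement has codimension $\ge2$ in a local complete intersection, so these sheaves are coherent, and \eqref{eq:biadd} extends. Define $\mc P_\gamma$ and $\mc P'_\gamma$ in the same way on the cyclic cover, descend, and push forward along the finite map to $Y_\gamma\times_BY_\gamma$. Over $B^\circ$, the curve $X_H$ is a spectral curve on the $H^\vee$-cover of $C$, and $\Theta_\chi$ is its intersection with a translate. So $\mc O(\Theta)$ is fiberwise a power $\mc D^k$, and we take $\Lambda=\mc P(\varphi^*\mc D^k,-)$ on the components of $Y_H$ which meet the preimage of $B^\circ$. On the other components we take $\Lambda=W^{[d_\gamma+d_\beta-d_\alpha]}$.

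\textit{Supports.} By additivity of the determinant of cohomology, $\mc P(a,-)$ on $\mc R_u$ is pulled back from the product of the Jacobians of the normalized $X_i$, through $m_i$ times the principal polarization on the $i$-th factor. So the dimension bound of Lemma \ref{lem:support} holds with the same proof. By the strict inequality, a subvariety $T$ attaining it meets the preimage of $B^\circ$.

The kernels of the four compositions in Proposition \ref{prop:iso}(i), and the classes $\mc K_\cup$ and $\mc K_\star$, are pushforwards of admissible sheaves. Their top cycles are thus the closures of their restrictions to $B^\circ$, which we have computed. So Propositions \ref{prop:iso}(i) and \ref{prop:cycles} hold over $B$. The remaining arguments use only these two statements and the inputs above. \qed

\section{The cohomology rings are different}\label{sec:example}
In the example below, $M$ contains a cycle of $n$ divisors, while $M^\vee$ has a transversal $A_{n-1}$ singularity. Orbifold rings of the latter kind were studied by Perroni \cite{P}. We tell the two rings apart by their zero divisors of degree two. Throughout, $n\ge7$ is odd and $d=e=0$.

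\subsection{The fibration}
Let $\gamma\in\Gamma$ have order $n$. Let $C'\to C$ be the corresponding cyclic cover, and $\sigma$ a generator of its Galois group. Gluing $t$ to $\sigma t$ gives a family of one-nodal covers of $C$, parametrized by $t\in C'$. Map it to a versal family $B^+$ as in \S\ref{sub:fixed}. On these curves $z_s(\gamma)$ is a primitive $n$-th root of unity, and only multiples of $\gamma$ become trivial on the normalization.

Along the image of $C'$, the discriminant is smooth and equal to $B^+_\gamma$. Removing closed subsets which miss this image, we get a connected open set $B\subset B^+$ with the following properties. The singular fibers lie over a smooth connected divisor $D$ and have one node. We have $B_\beta=D$ for the nonzero multiples $\beta$ of $\gamma$, and $B_\beta=\emptyset$ for $\beta\notin\langle\gamma\rangle$. The fibration $M\to B$ is good in the sense of \cite{L}: the smoothness and flatness conditions follow from Proposition \ref{prop:fixed}, and the support conditions from the same proposition and Theorem \ref{thm:main}(a).

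By \S\ref{sub:nodal}, in particular \eqref{eq:monodromy}, $\pi^{-1}(D)$ is a cycle of smooth divisors $E_k$, for $k\in\BZ/n$, permuted transitively by $\Gamma$. Each $E_k$ is a $\BP^1$-bundle with two disjoint sections $E_k\cap E_{k\pm1}$. The union of these sections is the fixed locus $Y\subset M$ of every nonzero multiple of $\gamma$. Its normal bundle is $N_1\oplus N_2$. Changing the generator $\gamma$, we may assume that it acts on $N_1$ by $e^{-2\pi i/n}$ and on $N_2$ by $e^{2\pi i/n}$. Put
\[y_j:=c_1(N_j),\qquad V:=H^2(M)^\Gamma,\qquad K:=\ker\big(V\to H^2(Y)\big).\]

\begin{lem}\label{lem:example}
(i) The classes $y_1,y_2\in H^2(Y)$ are linearly independent.

(ii) We have $K\cdot[E_k]=0$ for all $k$.

(iii) The $[E_k]$ span $H^2(M)/V$, with the single relation $\sum[E_k]=0$.
\end{lem}

\begin{proof}
(i) The sum $y_1+y_2$ is the pullback of $[D]|_D$. The normal bundle of $D$ is the tensor product of the tangent lines to the two branches of the node, so it has degree $2(2-2g(C'))\ne0$ on $C'$. As $Y\to D$ is smooth and projective, $y_1+y_2$ is nonzero on every component of $Y$. If the $y_j$ were dependent, we would have $y_j=r_j[D]$ with $r_1+r_2=1$. But the two sections of $E_k$ have normal bundles $N_1$ and $N_2$, and these are dual on the base of the $\BP^1$-bundle. This gives $r_1+r_2=0$, a contradiction.

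(ii) The restriction of $x\in K$ to $E_k$ is the sum of a class from the base and a multiple of the class of one section. Restricting to the other section shows that the first term vanishes. Restricting to the section itself, and using $y_j\ne0$, shows that the second does.

(iii) By Theorem \ref{thm:main}(a), the quotient has dimension $n-1$. An invariant class has the same degree on the rulings of all the $E_k$. The degrees of the $[E_k]$ on these rulings form the negative of the affine Cartan matrix of type $A_{n-1}$. It follows that a combination of the $[E_k]$ is invariant only when its coefficients are equal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
We have $H^2_{\CR}(M^\vee)=V\oplus\bigoplus_{a=1}^{n-1}\BC\,1_a$, where $1_a$ is the fundamental class of the sector $a\gamma$. By \eqref{eq:CR}, the product $1_a\star1_{a'}$ equals
\[y_1\,1_{a+a'}\ \text{ if }a+a'<n,\qquad[Y]\ \text{ if }a+a'=n,\qquad y_2\,1_{a+a'-n}\ \text{ if }a+a'>n.\]
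Identify $H^2_{\CR}(M^\vee)$ with $H^2(M)$ by the identity on $V$ and any isomorphism from $\bigoplus\BC\,1_a$ to the $\Gamma$-variant part. By Lemma \ref{lem:example}(iii), that part lies in the span of the $[E_k]$.

Let $Z_\star,Z_\cup\subset H^2\times H^2$ be the varieties of pairs $(x,x')$ with product zero. Write $x_V$ for the component of $x$ in $V$. Let $Z_0$ be the closed set of pairs with $x_Vx'_V=0$ such that either both classes lie in $V$, or one of them lies in $K$. It is contained in $Z_\star$, and by Lemma \ref{lem:example}(ii) also in $Z_\cup$. Finally, put
\[Z_K:=\{(a,a')\in K\times K:aa'=0\},\qquad r:=\dim Z_K.\]

\textbf{Step 1: $\dim(Z_\cup\setminus Z_0)\ge r+n-2$.}
The divisor $E_0$ is disjoint from $E_2,\dots,E_{n-2}$. Take nonzero classes $w\in\BC[E_0]$ and $w'\in\langle[E_2],\dots,[E_{n-2}]\rangle$, and take $(a,a')\in Z_K$. By Lemma \ref{lem:example}(ii) and (iii), the pairs $(w+a,w'+a')$ are distinct points of $Z_\cup\setminus Z_0$. They form a family of dimension $1+(n-3)+r$.

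\textbf{Step 2: $\dim(Z_\star\setminus Z_0)\le r+4$.}
Let $(x,x')\in Z_\star\setminus Z_0$. Write $x=x_V+\sum f_a1_a$, and put $f(t):=\sum_{a=1}^{n-1}f_at^a$ and $\xi:=x_V|_Y$. Use primes for the same data attached to $x'$. The component of $x\star x'=0$ in the sector $k\gamma$ reads
\begin{equation}\label{eq:zero}
f_k\,\xi'+f'_k\,\xi+(ff')_k\,y_1+(ff')_{k+n}\,y_2=0,\qquad1\le k\le n-1,
\end{equation}
where subscripts denote coefficients. If $f=0$, then $f'=0$ or $\xi=0$, and the pair lies in $Z_0$. So $f\ne0$, and likewise $f'\ne0$.

We claim that $\xi,\xi'\in\langle y_1,y_2\rangle$. Otherwise, reducing \eqref{eq:zero} modulo $y_1$ and $y_2$ shows that $f'$ is a nonzero multiple of $f$. Then \eqref{eq:zero} and Lemma \ref{lem:example}(i) give constants $\mu,\mu'$ with
\[(f^2)_k=\mu f_k,\qquad(f^2)_{k+n}=\mu'f_k\qquad(1\le k\le n-1).\]
Let $a\le a'$ be the lowest and highest exponents in $f$. Taking $k=a$ gives $\mu=0$, so $2a\ge n$. Taking $k=a'$ gives $\mu'=0$, so $2a'\le n$. This is impossible for odd $n$, which proves the claim.

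Write $\xi=f_0y_1+f_ny_2$ and $\tilde f:=\sum_{a=0}^nf_at^a$, and likewise for $\xi'$. By Lemma \ref{lem:example}(i), equation \eqref{eq:zero} says that $\tilde f\tilde f'$ is a combination of $1$, $t^n$ and $t^{2n}$. A nonzero polynomial has finitely many factorizations up to scalars, so the pairs $(\tilde f,\tilde f')$ form a set of dimension $\le4$. Once this pair is fixed, $x_V$ and $x'_V$ range over cosets of $K$, and the product $x_Vx'_V$ is prescribed. The solutions form an affine variety whose cone at infinity lies in $Z_K$, so it has dimension $\le r$. This proves Step 2.

\textbf{Step 3: conclusion.}
For a variety $Z$, let $Z^{\mathrm{big}}$ be the union of its irreducible components of dimension $\ge r+5$. Step 2 gives $Z_\star^{\mathrm{big}}\subset Z_0\subset Z_\cup$, and hence $Z_\star^{\mathrm{big}}\subset Z_\cup^{\mathrm{big}}$. Since $n-2\ge5$, Step 1 shows that this inclusion is strict.

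An isomorphism of graded algebras would give a linear automorphism of $H^2\times H^2$ carrying $Z_\cup^{\mathrm{big}}$ onto its proper closed subset $Z_\star^{\mathrm{big}}$. Iterating it would produce an infinite strictly decreasing chain of closed subsets of an affine space, which is impossible. \qed

\end{document}
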